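\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Anomalous dissipation in logarithmic time for the unforced planar MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct solutions of the unforced incompressible magnetohydrodynamic equations on the two-dimensional torus whose rate of energy dissipation stays bounded away from zero as the common value $\nu$ of the viscosity and the resistivity vanishes. The initial data converge to a standing Alfv\'en wave in any prescribed $C^s$ norm, and a fixed amount of energy is lost during one unit of time after a delay of order $\log(1/\nu)$. This delay is optimal for such data. For unit viscosity, it follows that data of squared $H^1$ norm $\mathcal{E}$ can produce enstrophy of order $\mathcal{E}^{3/2}$.

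The mechanism is a short-wave instability at the diffusive scale $\nu^{1/2}$. We establish it for waves that consist of thin colliding fronts, where the leading part of the period map is a commutator of two damping operators. Estimates in analytic norms then carry the unstable mode to an amplitude independent of $\nu$.
\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for the planar equations of incompressible magnetohydrodynamics (MHD),
\begin{equation}\label{MHD}
\left\{\begin{array}{l}
u_t+u\cdot\nabla u+\nabla p=B\cdot\nabla B+\nu\Delta u,\\
B_t+u\cdot\nabla B=B\cdot\nabla u+\nu\Delta B,\\
\nabla\cdot u=\nabla\cdot B=0,\qquad (u,B)|_{t=0}=(u_0,B_0),
\end{array}\right.
\end{equation}
where $(x,y)\in\T^2$, $\T=\R/2\pi\Z$, and $\nu>0$. Smooth data generate unique global smooth solutions \cite{ST}. The energy and the enstrophy,
$$
K=\frac12\int_{\T^2}(|u|^2+|B|^2),\qquad E=\frac12\int_{\T^2}(|\nabla u|^2+|\nabla B|^2),
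$$
are related by
\begin{equation}\label{balance}
\frac{dK}{dt}=-2\nu E.
\end{equation}

If $B=0$, the enstrophy cannot increase. Data bounded in $H^1$ then need a time of order at least $\nu^{-1}$ to lose a fixed amount of energy; see \cite{DP} for results with rougher data. A magnetic field is expected to change this picture. Pouquet \cite{Pouquet} predicted from a closure model that energy cascades to small scales in planar MHD. Biskamp and Welter \cite{BW} observed in simulations of decaying flows that the dissipation rate becomes independent of the diffusion coefficients. To our knowledge, it has remained open whether any family of solutions of (\ref{MHD}) with uniformly smooth data satisfies
\begin{equation}\label{question}
\liminf_{\nu\to0}\ \sup_{t\ge0}\ \nu E(t)>0.
\end{equation}

The rigorous theory has dealt with neighbouring questions. Ideal solutions conserve energy under a regularity condition of Onsager type \cite{CKS}, and in the plane they conserve the mean-square magnetic potential under much weaker assumptions \cite{FLS}. Rough weak solutions of MHD systems are constructed in \cite{FLS,GS,MNY}; these are not the classical solutions of (\ref{MHD}). Norm inflation near Couette flow in a magnetic field is studied in \cite{DKZ,KZ}. For the three-dimensional Navier--Stokes equations, anomalous dissipation was obtained with the help of forces in \cite{BD,CP}, and enhanced dissipation without forces in \cite{JY}.

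The same question arises for the damping of Alfv\'en waves. Linear phase mixing acts on the time scale $\nu^{-1/3}$ \cite{HP}. Similon and Sudan \cite{SS} argued that exponential separation of field lines in a three-dimensional field reduces this to $\log(1/\nu)$. We prove (\ref{question}) and show that the logarithmic time scale occurs in the nonlinear planar problem. Table I compares these results.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Setting & Time & Status\\ \hline
Planar flows with $B=0$ & at least $c\nu^{-1}$ & classical\\ \hline
Phase mixing \cite{HP} & $\nu^{-1/3}$ & linear theory\\ \hline
Chaotic fields in three dimensions \cite{SS} & $\log(1/\nu)$ & linear, formal\\ \hline
Standing Alfv\'en wave in (\ref{MHD}) & $\log(1/\nu)$ & Theorem \ref{main}\\ \hline
\end{tabular}
\end{center}
{\bf Table I:} Time needed to dissipate a fixed amount of energy.
\vspace{0.2cm}

Property (\ref{question}) can also be read as a law of enstrophy growth. For the Burgers equation with unit viscosity, the largest enstrophy reachable from initial enstrophy $\mathcal E$ is of order $\mathcal E^{3/2}$ \cite{AD,AP}. The same exponent was found numerically for the three-dimensional Navier--Stokes equations \cite{KYP}. We obtain it as a lower bound for planar MHD.

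The proof has a linear and a nonlinear part. In the linear part, as in the short-wave stability theory of \cite{LH}, we consider perturbations that oscillate rapidly across the magnetic lines. Such a perturbation is amplified when the lines are momentarily straightened, which is the Orr mechanism \cite{Orr}. Without diffusion, the contributions of the two travelling components to the next amplification cancel at leading order. We show that diffusion destroys this cancellation. This differs from the ideal parametric resonance in oscillating shear flows found in \cite{HBAL}. In the nonlinear part, we remove the background wave by a change of variables that follows its field lines. We then combine the high-order approximations of Grenier \cite{Grenier} with analytic norms of decreasing radius, as used for anisotropic limits of the Navier--Stokes equations in \cite{CGP,PZZ}.

Section 2 states the results. Section 3 treats a single collision of two fronts, and Section 4 deduces the linear instability. The change of variables is carried out in Section 5, and the transformed system is estimated in Section 6. Section 7 completes the proof of the main theorem.

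\section{Main results}

For every smooth function $F$ on $\T$, the standing Alfv\'en wave
\begin{equation}\label{wave}
u_*=\big(0,\,F(t+x)-F(t-x)\big),\qquad B_*=\big(1,\,F(t+x)+F(t-x)\big)
\end{equation}
solves (\ref{MHD}) with $\nu=0$. For $\nu>0$, the corresponding solution is $e^{\nu t\partial_x^2}(u_*,B_*)$, and its dissipation rate is $O(\nu)$. Very small perturbations can behave differently.

\begin{theorem}\label{main}
There are a real trigonometric polynomial $F$ with zero mean and constants $\sigma,c,C>0$ with the following property. For every integer $s\ge1$ there is $\nu_s>0$ such that, for each $\nu\in(0,\nu_s)$, one can find real-analytic divergence-free data with
\begin{equation}\label{close}
\|(u_0,B_0)-(u_*,B_*)|_{t=0}\|_{C^s}\le\nu^s
\end{equation}
for which the solution of (\ref{MHD}) satisfies
\begin{equation}\label{anomaly}
c\le\nu E(t)\le C\quad\mbox{for all }t\in[T-1,T],\qquad T=\frac{2s}{\sigma}\log\frac1\nu .
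\end{equation}
Moreover, $|u|+|B|\le C$ on $\T^2\times[0,T]$.
\end{theorem}

Since $c$ does not depend on $s$, we may let $s$ grow slowly as $\nu\to0$. Together with (\ref{balance}), this gives our first corollary.

\begin{corollary}
There are data converging in $C^\infty(\T^2)$ as $\nu\to0$, and times $T_\nu$, such that $K(T_\nu-1)-K(T_\nu)\ge2c$ for all small $\nu$. The ratio $T_\nu/\log(1/\nu)$ can be made to diverge as slowly as desired.
\end{corollary}

The rescaled fields $\nu^{-1}(u,B)(\cdot,t/\nu)$ solve (\ref{MHD}) with unit viscosity. Taking $s=1$ and $\nu$ a suitable multiple of $\mathcal E^{-1/2}$ gives the second corollary.

\begin{corollary}
Let $\nu=1$. For every large $\mathcal E$ there is a smooth solution of (\ref{MHD}) with $K(0)+E(0)\le\mathcal E$ and
$$
E(T_*)\ge c'\mathcal E^{3/2}\quad\mbox{at a time}\quad T_*\le C'\mathcal E^{-1/2}\log\mathcal E,
$$
where $c',C'>0$ are absolute constants.
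\end{corollary}

The delay in (\ref{anomaly}) has the optimal order in both $\nu$ and $s$.

\begin{lemma}
Let $L_0=2\|F'\|_{L^\infty}$. If smooth data satisfy (\ref{close}), then $K(0)-K(t)\to0$ as $\nu\to0$, uniformly for $0\le t\le\frac{s}{2L_0}\log\frac1\nu$.
\end{lemma}

\begin{proof}
In the Els\"asser variables $z^\pm=u\pm B$, system (\ref{MHD}) reads
\begin{equation}\label{elsasser}
z^\pm_t+z^\mp\cdot\nabla z^\pm+\nabla p=\nu\Delta z^\pm,\qquad\nabla\cdot z^\pm=0.
\end{equation}
Let $e=(e^+,e^-)$ be the difference between the given solution and $e^{\nu t\partial_x^2}(u_*\pm B_*)$. The gradients of the latter fields are bounded by $L_0$, so
$$
\tfrac12\tfrac{d}{dt}\|e\|_{L^2}^2+\nu\|\nabla e\|_{L^2}^2\le L_0\|e\|_{L^2}^2 .
$$
Gronwall's inequality and (\ref{balance}) give $K(0)-K(t)\le C(\nu t+\nu^{2s}e^{2L_0t})$.
\end{proof}

We shall see in Section 5 that perturbations of (\ref{wave}) with wavenumber $(\mu/\nu)^{1/2}$ in $y$ are governed, as $\nu\to0$, by the system
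\begin{equation}\label{short}
(\partial_t\mp\partial_x)p^\pm+\mu\lambda p^\pm+\frac{2b_*}{\lambda}F'(t\pm x)\,p^\mp=0,\qquad x\in\T,
\end{equation}
where $b_*=F(t+x)+F(t-x)$ and $\lambda=1+b_*^2$. Let $\mathcal M(F,\mu)$ be its solution operator from $t=0$ to $t=2\pi$ on $L^2(\T;\mathbb C^2)$.

\begin{theorem}\label{linear}
There are a real trigonometric polynomial $F$ with zero mean and a number $\mu_0>0$ such that $\mathcal M(F,\mu_0)$ has an eigenvalue of modulus greater than one.
\end{theorem}

\begin{remark}
Theorem \ref{main} concerns particular data, which depend on $\nu$ and have a nonzero mean magnetic field. It makes no claim about generic data or about a time interval independent of $\nu$. For data converging in $C^\infty$, anomalous dissipation on a fixed interval would require a singularity of the ideal solution.
\end{remark}

We repeatedly use the fact that an isolated eigenvalue of finite algebraic multiplicity has a nearby eigenvalue after any sufficiently small perturbation in operator norm \cite[Chapter IV, \S3]{Kato}. Spectral statements refer to complexified spaces.

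\section{Collision of two thin fronts}

Let $H=L^2(-1,1)$, let $H_0$ be its subspace of functions with zero mean, and let $\Pi$ be the orthogonal projection onto $H_0$. We write $(Rh)(y)=h(-y)$ and denote by $Jh$ the primitive of $h$ with zero mean. By Hardy's inequality, the operators
$$
U_+h=h-\frac1{1+y}\int_{-1}^yh,\qquad U_-h=h-\frac1{1-y}\int_y^1h
$$
are bounded on $H$. They annihilate constants, and $RU_+=U_-R$.

\begin{lemma}\label{commutator}
The maps $U_\pm:H_0\to H$ are unitary. Define operators on $H_0$ by
$$
S_\pm=U_\pm^{-1}(1\pm y)^2U_\pm,\qquad C_\tau=e^{-\tau S_+}e^{-\tau S_-}-e^{-\tau S_-}e^{-\tau S_+}.
$$
For all small $\tau>0$, the compact operator $JRC_\tau$ has a nonzero eigenvalue.
\end{lemma}

\begin{proof}
Let $h\in H_0$ be real and put $\Phi(y)=\int_{-1}^yh$, so that $\Phi(\pm1)=0$. Integration of the identity
$$
\big(\Phi^2/(1+y)\big)'=h^2-(U_+h)^2
$$
shows that $U_+$ is an isometry on $H_0$. It is onto because $U_+(1+y)^j=\frac j{j+1}(1+y)^j$. By reflection, $U_-$ is unitary as well.

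Since $(1\pm y)U_\pm h=(1\pm y)h\mp\Phi$, integration by parts gives
$$
\langle S_\pm h,h\rangle=\int_{-1}^1\big((1\pm y)^2h^2+2\Phi^2\big)\,dy .
$$
Therefore $S_\pm=S\pm2\Pi y$ with $S=1+\Pi y^2+2\mathcal N$. Here $\mathcal N$ is the inverse of $-\partial_y^2$ on $H_0$ with Neumann conditions, and its kernel is
$$
\mathcal N(x,y)=-\tfrac12|x-y|+\tfrac14(x^2+y^2)+\tfrac16 .
$$
Up to the final projection $\Pi$, the commutators $[\Pi y,\Pi y^2]$ and $[\Pi y,\mathcal N]$ have the kernels $\frac12xy(x-y)$ and $(x-y)\mathcal N(x,y)$. Hence $[\Pi y,S]$ has the kernel
$$
-(x-y)|x-y|+\tfrac12(x^3-y^3)+\tfrac13(x-y).
$$
Functions of one variable do not contribute on $H_0$, so
$$
[S_+,S_-]h=4[\Pi y,S]h=-4\Pi\int_{-1}^1(x-y)|x-y|\,h(y)\,dy .
$$
If $h$ is even, the last integral is odd in $x$, and we obtain
$$
JR[S_+,S_-]h=\frac43\,\Pi\int_{-1}^1|x-y|^3h(y)\,dy .
$$
On the even functions in $H_0$, this operator is compact and self-adjoint. It is nonzero because the fourth derivative of the right side is $16h$. It therefore has a nonzero eigenvalue. The lemma follows since $\tau^{-2}C_\tau\to[S_+,S_-]$ in norm as $\tau\to0$.
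\end{proof}

A collision of two fronts will be described by the system
\begin{equation}\label{goursat}
P_g=-\frac{\ell'}{\ell}\,Q,\qquad Q_f=-\frac{\ell'}{\ell}\,P,\qquad(f,g)\in[-1,1]^2,
\end{equation}
where $r=f+g$, $\ell(r)=(r^2+\kappa^2)^{1/2}$, and $\kappa>0$ is small. The incoming data are $P\in H$ on one of the sides $g=\pm1$ and $Q\in H$ on one of the sides $f=\pm1$. Successive approximation gives a unique solution with $P\in C_g(L^2_f)$ and $Q\in C_f(L^2_g)$. The outgoing data are the traces on the opposite sides. There are two kinds of collision. In the first, the diagonal $r=0$ acts as a mirror.

\begin{lemma}\label{mirror}
Let the incoming sides be $g=1$ and $f=-1$, or $g=-1$ and $f=1$. The map from incoming to outgoing data is an isometry of $H^2=H\times H$ and converges strongly as $\kappa\to0$. In the limit, the traces on $g=1$ and $f=1$ determine each other through
\begin{equation}\label{pair}
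P(\cdot,1)=U_+h,\qquad Q(1,\cdot)=RU_-h,\qquad h\in H_0,
\end{equation}
independently of the other two traces.
\end{lemma}

\begin{proof}
By the symmetry $(f,P)\leftrightarrow(g,Q)$, it suffices to treat the first choice of sides. The isometry follows from $(Q^2)_f=(P^2)_g$. If sources $e_1,e_2$ are added to the right sides of (\ref{goursat}), then
$$
(e^{g-f}Q^2)_f-(e^{g-f}P^2)_g+e^{g-f}(P^2+Q^2)=2e^{g-f}(Qe_2-Pe_1).
$$
Thus the sources change the outgoing data by at most $C\|(e_1,e_2)\|_{L^2}$, uniformly in $\kappa$.

Let $h=\Phi'\in H_0$ be a polynomial. Then $\eta=(\Phi(f)-\Phi(-g))/r$ is a polynomial with $(r\eta)_{fg}=0$. The Lipschitz pair $(P,Q)=\max(r,0)(\eta_f,\eta_g)$ solves (\ref{goursat}) with the sources
$$
(e_1,e_2)=-\mathbf 1_{r>0}\,\kappa^2\ell^{-2}(\eta_g,\eta_f),
$$
which tend to zero in $L^2$. It has the traces (\ref{pair}) and vanishes on the other two sides. The reflection $(f,g)\mapsto(-f,-g)$ gives approximate solutions supported in $r\le0$. The incoming data of these two families span a dense subspace of $H^2$, which proves the lemma.
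\end{proof}

In the second kind of collision, the data cross the diagonal and are amplified by a factor of order $\kappa^{-1}$.

\begin{lemma}\label{burst}
Let $\mathcal B_\kappa$ map the incoming data $P_0=P(\cdot,-1)$, $Q_0=Q(-1,\cdot)$ to $(P(\cdot,1),Q(1,\cdot))$. As $\kappa\to0$, the operators $\kappa\mathcal B_\kappa$ converge in norm to the compact operator $\mathcal B(P_0,Q_0)=\pi(U_+Z,RU_-Z)$, where
\begin{equation}\label{Z}
Z(y)=(1-y)\int_{-1}^y\frac{P_0(f)}{1-f}\,df+(1+y)\int_{-1}^{-y}\frac{Q_0(g)}{1-g}\,dg .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{goursat}), there is $\eta$ with $(P,Q)=\ell(\eta_f,\eta_g)$ and $\eta(-1,-1)=0$. The function $\zeta=\ell\eta$ satisfies $\zeta_{fg}=\kappa^2\ell^{-4}\zeta$. With $\zeta_1=\zeta(\cdot,-1)$ and $\zeta_2=\zeta(-1,\cdot)$, this means
\begin{equation}\label{volterra}
\zeta(f,g)=\zeta_1(f)+\zeta_2(g)+\int_{-1}^f\int_{-1}^g\kappa^2\ell^{-4}\zeta .
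\end{equation}
Since $|\ell'|\le1$ and $\ell\ge|r|$, we have
$$
|\zeta_1'(f)|\le|P_0(f)|+\int_{-1}^f\frac{|P_0(f')|}{1-f'}\,df' .
$$
The dual Hardy inequality gives $\|\zeta_1'\|_H\le3\|P_0\|_H$, and similarly for $\zeta_2$. These bounds also hold for $\kappa=0$. Thus $Z'$ is bounded in $H$ by the data, and $\mathcal B$ is compact.

To prove convergence in norm, it is now enough to take a sequence $\kappa\to0$ with data converging weakly to $(P_0,Q_0)$, and to show that the outgoing data, multiplied by $\kappa$, converge strongly to $\mathcal B(P_0,Q_0)$. Along such a sequence, $\zeta_1$ and $\zeta_2$ converge uniformly, and $\zeta_1(y)+\zeta_2(-y)\to Z(y)$.

Consider the increasing function
$$
\psi(r)=\sqrt{1+r^2}\,\Big(\frac\pi2+\arctan r\Big).
$$
It satisfies $\psi''=(1+r^2)^{-2}\psi$, $\psi(-\infty)=1$, $\psi'(-\infty)=0$, and $\psi'(+\infty)=\pi$. As a function of $f+g$, it solves $\psi=1+\mathcal V\psi$, where
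$$
(\mathcal Ve)(f,g)=\int_{-\infty}^f\int_{-\infty}^g\frac{e(f',g')}{(1+(f'+g')^2)^2}\,dg'df' .
$$
On functions of $r$, this is the Volterra operator with kernel $(r-r')(1+r'^2)^{-2}$. For $r$ bounded above, the kernel has an integrable majorant in $r'$, so $\mathcal V^j\psi\to0$ pointwise as $j\to\infty$. Comparison of the Neumann series for (\ref{volterra}) with that for $\psi$ gives
\begin{equation}\label{majorant}
|\zeta(f,g)|\le C\psi(r/\kappa).
\end{equation}

Fix $y\in(-1,1)$, extend $\zeta$ by zero outside the square, and put
$$
e(f,g)=\limsup\big|\zeta(y+\kappa f,-y+\kappa g)-Z(y)\psi(f+g)\big| .
$$
By (\ref{volterra}), (\ref{majorant}), and Fatou's lemma, $e\le C\psi$ and $e\le\mathcal Ve$. Hence $e=0$. Differentiating (\ref{volterra}), we find
$$
\kappa\zeta_f(y,1)=\kappa\zeta_1'(y)+\int_\R\frac{\zeta(y,-y+\kappa g)}{(1+g^2)^2}\,dg\ \longrightarrow\ Z(y)\int_\R\psi''=\pi Z(y),
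$$
and the convergence holds in $H$ by (\ref{majorant}). Finally,
$$
P(y,1)=\zeta_f(y,1)-\frac{1+y}{(1+y)^2+\kappa^2}\Big(\zeta_2(1)+\int_{-1}^y\zeta_f(f,1)\,df\Big).
$$
Hardy's inequality and dominated convergence give $\kappa P(\cdot,1)\to\pi U_+Z$ in $H$. Exchanging $f$ and $g$ gives $\kappa Q(1,\cdot)\to\pi U_+RZ=\pi RU_-Z$.
\end{proof}

\section{Proof of Theorem \ref{linear}}

We first record the spectral structure of the period map.

\begin{lemma}\label{quasi}
The operator $\mathcal M(F,\mu)$ is the sum of a compact operator and an operator of norm at most $e^{-2\pi\mu}$. It depends continuously in norm on $F\in C^1(\T)$.
\end{lemma}

\begin{proof}
Expand the solution of (\ref{short}) in a Duhamel series with respect to the coupling term. The series converges in operator norm, which gives the continuity. Its first term is damped transport, with $\lambda\ge1$. Its second term integrates $p^\mp(x\pm t\mp2t',0)$ over $t'\in[0,t]$ against a bounded kernel, so it is a Hilbert--Schmidt operator. Every later term is a time integral of bounded operators applied to the second one, and is compact as well.
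\end{proof}

Let $\chi$ be a smooth function equal to $-1$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\chi'>0$ on $(0,1)$. Fix $\tau>0$ as in Lemma \ref{commutator}. For small $\kappa,d>0$, define
\begin{equation}\label{fronts}
F(\alpha)=\kappa^{-1}\chi(\alpha/d)\ \mbox{ on }[0,\pi],\qquad F(\alpha+\pi)=-F(\alpha),\qquad\mu_0=2\tau\kappa^2/\pi .
\end{equation}
In the variables $\alpha=t-x$ and $\beta=t+x$, system (\ref{short}) becomes
$$
p^-_\beta=-\frac{\mu_0\lambda}2p^--\frac{b_*}\lambda F'(\alpha)p^+,\qquad
p^+_\alpha=-\frac{\mu_0\lambda}2p^+-\frac{b_*}\lambda F'(\beta)p^- .
$$
We look for solutions $p^-=F'(\alpha)P$ and $p^+=F'(\beta)Q$. They are supported on the fronts $\alpha\in I_i$ and $\beta\in I_j$, respectively, where $I_i=[i\pi,i\pi+d]$.

On the square $I_i\times I_j$, labelled $(i,j)$, we use the coordinates $f=\kappa F(\alpha)$ and $g=\kappa F(\beta)$. Then $b_*=r/\kappa$ and $\lambda=\ell^2/\kappa^2$, and the equations are
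\begin{equation}\label{damped}
P_g=-\frac{\ell'}\ell Q-\frac\tau\pi\ell^2\frac{d\beta}{dg}P,\qquad
Q_f=-\frac{\ell'}\ell P-\frac\tau\pi\ell^2\frac{d\alpha}{df}Q .
\end{equation}
The incoming sides are $g=-(-1)^j$ and $f=-(-1)^i$. The functions $d\beta/dg$ and $d\alpha/df$ have $L^1$ norm $d$. For fixed $\kappa$, the collision map of (\ref{damped}) therefore converges in norm to that of (\ref{goursat}) as $d\to0$.

Outside the squares the equations decouple. The outgoing trace of $P$ travels from $(i,j)$ to $(i,j+1)$, and that of $Q$ travels to $(i+1,j)$. Each is multiplied by $\exp(-\tau(1-d/\pi)\ell^2)$, with $\ell$ evaluated on its outgoing side.

We impose the symmetry
$$
(P,Q)_{i+1,j-1}(f,g)=(P,Q)_{i,j}(-f,-g),
$$
which says that $p^\pm$ change sign under $x\mapsto x+\pi$. The incoming data of the square $(0,0)$ then determine a solution of (\ref{short}) in $L^2(\T)$ for $t\ge d$. Let $\mathcal T_{\kappa,d}$ be the operator on $H^2$ that takes these data to the incoming data of the square $(1,1)$ and then applies $R$ to both components. An eigenvector of $\mathcal T_{\kappa,d}$ with eigenvalue $z\ne0$ gives a nonzero solution which is multiplied by $-z$ after time $\pi$. Hence $z^2$ is an eigenvalue of $\mathcal M(F,\mu_0)$.

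As $d\to0$, the operator $\mathcal T_{\kappa,d}$ converges in norm to $\mathcal W_\kappa\mathcal B_\kappa$. The factor $\mathcal W_\kappa$ consists of damping, the collisions $(0,1)$ and $(1,0)$, damping again, and reflection. By Lemma \ref{mirror}, it is uniformly bounded and has a strong limit $\mathcal W$. Since $\mathcal B$ is compact, Lemma \ref{burst} gives
\begin{equation}\label{limit}
\kappa\,\mathcal W_\kappa\mathcal B_\kappa\to\mathcal W\mathcal B\quad\mbox{in norm as }\kappa\to0 .
\end{equation}

For $h\in H_0$, write $\iota h=(U_+h,RU_-h)$, and follow the two components of $\iota h$ under $\mathcal W$. The first is damped to $U_+e^{-\tau S_+}h$. In the square $(0,1)$ it is reflected into the $Q$-trace $RU_-e^{-\tau S_+}h$, and it reaches $(1,1)$ as $RU_-h_2$. The second passes through $(1,0)$ and reaches $(1,1)$ as the $P$-trace $U_+h_1$. Here
$$
h_1=e^{-\tau S_+}e^{-\tau S_-}h,\qquad h_2=e^{-\tau S_-}e^{-\tau S_+}h .
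$$
By Lemma \ref{mirror}, the other incoming data of $(0,1)$ and $(1,0)$ do not affect these traces. After the final reflection, $\mathcal W\iota h=(U_-Rh_1,U_-h_2)$.

For $k\in H_0$, the function $(1-y)^{-1}\int_{-1}^yk$ has the derivative $(1-y)^{-1}U_-k$. Applied to the data $\mathcal W\iota h$, formula (\ref{Z}) thus gives
$$
Z(y)=\int_{-1}^yRh_1+\int_{-1}^{-y}h_2,\qquad Z'=R(h_1-h_2)=RC_\tau h .
$$
Consequently,
$$
\mathcal B\mathcal W\iota=\pi\,\iota\,JRC_\tau .
$$
By Lemma \ref{commutator}, $\mathcal B\mathcal W$ has a nonzero eigenvalue, and so does $\mathcal W\mathcal B$.

By (\ref{limit}), we can fix $\kappa$ so small that the compact operator $\mathcal W_\kappa\mathcal B_\kappa$ has an eigenvalue of modulus greater than one. We then fix $d$ so small that the same holds for $\mathcal T_{\kappa,d}$, and hence for $\mathcal M(F,\mu_0)$. By Lemma \ref{quasi}, the latter eigenvalue is isolated and has finite multiplicity. It persists when the function (\ref{fronts}) is replaced by a Fourier partial sum of high order. Theorem \ref{linear} is proved. \qed

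\section{MHD equations in flux coordinates}

From now on, $F$ is given by Theorem \ref{linear}. An energy estimate for (\ref{short}) shows that $\|\mathcal M(F,\mu)\|<1$ for large $\mu$. Choose an integer $n_*\ge1$ that maximizes the spectral radius of $\mathcal M(F,n_*^2\mu_0)$, and set $\mu=n_*^2\mu_0$. Then, for some $\sigma>0$,
\begin{equation}\label{top}
{\rm spr}\,\mathcal M(F,n^2\mu)\le{\rm spr}\,\mathcal M(F,\mu)=e^{2\pi\sigma},\qquad n\ge1 .
\end{equation}
For small $\nu$, put
$$
N=\lfloor(\mu/\nu)^{1/2}\rfloor,\qquad\eps=1/N,\qquad\mu_\nu=\nu N^2=\mu+O(\eps).
$$

We consider solutions of (\ref{elsasser}) which have period $2\pi/N$ in $y$ and the same spatial means as the wave (\ref{wave}). Both properties are preserved by the evolution. Denoting the average in $y$ by $\langle\cdot\rangle$, we write
$$
z^\pm=(\pm1,m^\pm(x,t))+w^\pm,\qquad\langle w^\pm\rangle=0,\qquad m^\pm=V\pm b .
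$$
Averaging (\ref{elsasser}) gives
\begin{equation}\label{mean}
(\partial_t\mp\partial_x)m^\pm=\mu_\nu\eps^2m^\pm_{xx}-\partial_x\langle w_1^\mp w_2^\pm\rangle .
\end{equation}
By (\ref{mean}), and since $b$ has zero mean, there is a function $Y(x,t)$, periodic in $x$, with
$$
Y_x=b,\qquad Y_t=V-\tfrac12\langle w_1^-w_2^+-w_1^+w_2^-\rangle+\nu b_x .
$$
We replace $y$ by the variable $\theta=N(y-Y(x,t))\in\T$, which is constant along the mean magnetic lines. This substitution preserves $L^2$ norms.

Let $\eps\phi^\pm$ be the stream function of $w^\pm$ with $\langle\phi^\pm\rangle=0$. In the new variables,
$$
w^\pm=D\phi^\pm,\qquad D=(\partial_\theta,\ b\partial_\theta-\eps\partial_x).
$$
The operators $\nu\Delta$, $w^\mp\cdot\nabla$, and $\partial_t+(\mp1,m^\mp)\cdot\nabla$ become
$$
-\mu_\nu D^*D,\qquad\phi^\mp_\theta\partial_x-\phi^\mp_x\partial_\theta,\qquad\partial_t\mp\partial_x+(\Omega-\mu_\nu\eps b_x)\partial_\theta,
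$$
respectively. The drift $\Omega$ has the two representations
\begin{equation}\label{drift}
\Omega=\tfrac12\langle w_1^+\phi_x^--w_1^-\phi_x^+\rangle,\qquad\eps\Omega=\tfrac12\langle w_1^-w_2^+-w_1^+w_2^-\rangle .
\end{equation}
In particular, no negative power of $\eps$ remains.

Let $\xi=(k,n)\in\Z^2$ be dual to $(x,\theta)$. On the modes $n\ne0$, let $\Lambda$ be the multiplier with symbol $in(1+\eps^2k^2/n^2)^{1/2}$. Define
$$
v^\pm=\Lambda\phi^\pm,\qquad G=D\Lambda^{-1},\qquad\nabla_\eps=(\eps\partial_x,\partial_\theta),
$$
so that $w^\pm=Gv^\pm$ and $\Lambda^2=\nabla_\eps\cdot\nabla_\eps$. The operator $G$ is the isometry $(\partial_\theta,-\eps\partial_x)\Lambda^{-1}$ followed by the matrix $\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$. Hence, on $L^2$,
\begin{equation}\label{coercive}
G^*G\ge(2+\|b\|_{L^\infty}^2)^{-1}.
\end{equation}

Commuting the mean transport operator with the skew gradient produces the term $m_x^\mp w_1^\pm\mathbf e_2$, where $\mathbf e_2=(0,1)$. The adjoint $G^*$ annihilates pressure gradients and fields independent of $\theta$. Applying $(G^*G)^{-1}G^*$ to (\ref{elsasser}), we obtain
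\begin{equation}\label{fluct}
(\partial_t\mp\partial_x)v^\pm=\mu_\nu\Lambda^2G^*Gv^\pm-\Lambda\big((\Omega-\mu_\nu\eps b_x)w_1^\pm\big)-(G^*G)^{-1}G^*\mathcal H^\pm,
\end{equation}
where
$$
\mathcal H^\pm=(m_x^\mp w_1^\pm+m_x^\pm w_1^\mp)\mathbf e_2+w_1^\mp w_x^\pm-\phi_x^\mp w_\theta^\pm .
$$

The viscous standing wave corresponds to $v^\pm=0$ and $m_\nu^\pm=e^{\nu t\partial_x^2}m_*^\pm$, where $m_*^\pm=\pm2F(t\pm x)$. We denote the associated $b$ and $G$ by $b_\nu$ and $G_\nu$. With $\tilde m^\pm=m^\pm-m_\nu^\pm$, the exact system (\ref{mean}), (\ref{fluct}) takes the form
\begin{equation}\label{abstract}
X_t=\mathcal F(X),\qquad X=(\tilde m^+,\tilde m^-,v^+,v^-),\qquad\mathcal F(0)=0 .
\end{equation}
We suppress the dependence of $\mathcal F$ on $t$ and $\nu$. Linearizing at $X=0$ and setting $\eps=\nu=0$, we get the system $X_t=\mathcal L_0X$ given by
\begin{equation}\label{L0}
\begin{aligned}
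(\partial_t\mp\partial_x)\tilde m^\pm&=0,\\
(\partial_t\mp\partial_x)v^\pm&=\mu\lambda v^\pm_{\theta\theta}-\frac{b_*}\lambda\big(m^\mp_{*,x}v^\pm+m^\pm_{*,x}v^\mp\big).
\end{aligned}
\end{equation}
Since $(\partial_t\mp\partial_x)b_*=m^\mp_{*,x}$, the substitution $v^\pm=\lambda^{-1/2}p^\pm e^{in\theta}$ turns the second equation into (\ref{short}) with $n^2\mu$ in place of $\mu$.

\section{Estimates in analytic norms}

Let $\rho_0>0$ be a small constant, to be fixed in this section. For $0\le\rho\le\rho_0$ and $0\le\gamma\le4$, define
$$
\|X\|_\rho^2=\sum_\xi(1+\rho_0|\xi|)^6e^{2\rho|\xi|}|\hat X(\xi)|^2,\qquad
|X|_\gamma^2=\sum_\xi(1+\rho_0|\xi|)^{2\gamma}e^{2\rho|\xi|_*}|\hat X(\xi)|^2,
$$
where $|\xi|_*=\min(|\xi|,\eps^{-2})$. The second norm, in which $\rho$ is implicit, is finite for every smooth function. Its inner product is denoted by $(\cdot,\cdot)_\gamma$. All constants below are independent of $\nu$. The first norm is an algebra norm up to a constant. Since $|\xi|_*$ is subadditive, the usual Sobolev product estimate also holds:
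\begin{equation}\label{tame}
|fg|_\gamma\le C\big(|f|_\gamma|g|_2+|f|_2|g|_\gamma\big),\qquad2\le\gamma\le4 .
\end{equation}

The logarithm of each of these Fourier weights has Lipschitz constant at most $5\rho_0$. Consider multiplication by an analytic function of $x$, such as $b_\nu$ or a coefficient of (\ref{L0}). Expansion of this function in a Fourier series shows that conjugation by the weight changes the operator by $O(\rho_0)$ in the $L^2$ operator norm, uniformly in $t$. In the same way, conjugation by $\Lambda$ changes it by $O(\eps)$.

\begin{lemma}\label{semigroup}
Let $\rho_0$ be small. For every $\rho\in[0,\rho_0]$ there are $C$ and $q$ such that the solutions of (\ref{L0}) satisfy
\begin{equation}\label{growth}
\|X(t)\|_\rho\le C(1+t-t')^qe^{\sigma(t-t')}\|X(t')\|_\rho,\qquad t\ge t' .
\end{equation}
There is also a real solution $e^{\sigma t}X_\sharp(t)$ with $\tilde m^\pm=0$, containing only the modes $n=\pm1$, such that for all $t\ge0$,
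\begin{equation}\label{mode}
\|X_\sharp(t)\|_{\rho_0}\le\tfrac12,\qquad\|X_\sharp(t)\|_{L^2}\ge c_\sharp>0 .
\end{equation}
\end{lemma}

\begin{proof}
The components $\tilde m^\pm$ are translated, and the modes in $\theta$ decouple. After conjugation by the weight, multiplication by $\lambda$ has real part at least $\frac12$. An energy estimate shows that the modes with $|n|\ge n_0$ do not grow, where $n_0$ is independent of small $\rho_0$.

For each of the remaining modes, the period map on $L^2$ is similar to $\mathcal M(F,n^2\mu)$. By Lemma \ref{quasi}, its essential spectral radius is less than one. Conjugation by the weight changes the generator by a bounded operator of size $O(\rho_0)$, and the period map by the same order. For small $\rho_0$, the period map on the weighted space therefore also has essential spectral radius less than one. Its spectrum outside the open unit disc consists of finitely many eigenvalues of finite multiplicity. The eigenvectors belong to $L^2$, so these eigenvalues have modulus at most $e^{2\pi\sigma}$ by (\ref{top}). This proves (\ref{growth}), where the polynomial factor accounts for Jordan blocks.

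Let $z$ be an eigenvalue on $L^2$ for $n=1$ with $|z|=e^{2\pi\sigma}$. The period map on the weighted space has an eigenvalue close to $z$. That eigenvalue is also one on $L^2$, where $z$ is isolated, so it equals $z$ when $\rho_0$ is small. Let $v(t)$ be the solution starting from its eigenvector. The norms of $e^{-\sigma t}v(t)$ are positive, continuous, and periodic. A small multiple of ${\rm Re}(e^{i\theta-\sigma t}v(t))$ satisfies (\ref{mode}).
\end{proof}

We decrease $\rho_0$ once more, using (\ref{coercive}) and the conjugation estimates. For small $\nu$, the operator $G_\nu^*G_\nu$ then has a uniformly bounded inverse in all the norms above, and
\begin{equation}\label{diffusion}
-(\Lambda^2G_\nu^*G_\nu v,v)_3=(\Lambda G_\nu^*G_\nu\Lambda^{-1}\Lambda v,\Lambda v)_3\ge c|\nabla_\eps v|_3^2 .
\end{equation}
The number $\rho_0$ is now fixed. By a Neumann series, $(G^*G)^{-1}G^*$ is a bounded operator in the norm $|\cdot|_{5/2}$ and depends on $X$ in a Lipschitz way, as long as $X$ is small in $|\cdot|_3$. The same holds with both norms replaced by $\|\cdot\|_\rho$.

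\begin{lemma}\label{nonlinear}
There is $a_0>0$ such that the following holds for small $\nu$ and $0\le t\le\eps^{-1}$.

{\rm(i)} Let $\mathcal R=\mathcal F-\mathcal L_0$ and $0\le\rho'<\rho\le\rho_0$. If $\|X_1\|_\rho,\|X_2\|_\rho\le a\le a_0$, then
$$
\|\mathcal R(X_1)-\mathcal R(X_2)\|_{\rho'}\le C_{\rho,\rho'}(\eps+a)\|X_1-X_2\|_\rho .
$$

{\rm(ii)} Let $0\le\rho\le\rho_0/4$. If $\|X\|_{\rho_0/2}\le a\le a_0$ and $e$ is smooth with $|e|_3\le a$, then
$$
(\mathcal F(X+e)-\mathcal F(X),e)_3\le C|e|_3^2-c|\nabla_\eps e|_3^2+Ca|e|_{7/2}^2 .
$$
\end{lemma}

\begin{proof}
(i) Passing from $\rho$ to $\rho'$ absorbs any fixed number of derivatives. The nonlinear part of $\mathcal F$ vanishes to second order at zero, so the algebra property gives it a Lipschitz constant $Ca$. For the linear part, the symbols of $\partial_\theta\Lambda^{-1}-1$, $\eps\partial_x\Lambda^{-1}$, and $\Lambda-\partial_\theta$ are $O(\eps|k|)$. The differences $\mu_\nu-\mu$ and $m_\nu^\pm-m_*^\pm$ are $O(\eps)$. Together with the identity
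$$
(G_\nu^*G_\nu)^{-1}-\lambda^{-1}=(G_\nu^*G_\nu)^{-1}(\lambda-G_\nu^*G_\nu)\lambda^{-1},
$$
this shows that the linear part of $\mathcal F$ differs from $\mathcal L_0$ by $O(\eps)$ between the two norms.

(ii) In the linear part of $\mathcal F$, the terms $\pm\partial_x$ are skew-adjoint. The diffusion terms contribute $-c|\nabla_\eps e|_3^2$ by (\ref{mean}) and (\ref{diffusion}). The other linear terms contribute at most $C|e|_3(|e|_3+|\nabla_\eps e|_3)$.

The nonlinear terms of second order are multiples of
$$
\Lambda^2(G^*G-G_\nu^*G_\nu)v^\pm\quad\mbox{and}\quad\Lambda\big(\eps(b-b_\nu)_xw_1^\pm\big).
$$
They are polynomial in $X$. Move one factor $\Lambda$ onto $e$, and use the Leibniz rule for $\nabla_\eps$, estimate (\ref{tame}), and $|X|_4\le Ca$. Their contribution is at most $Ca(|e|_3+|\nabla_\eps e|_3)|\nabla_\eps e|_3$.

For the remaining nonlinear terms, first write
$$
\Lambda(\Omega w_1^\pm)=(\partial_\theta\Lambda^{-1})(\Omega\,\partial_\theta w_1^\pm)+(\eps\partial_x\Lambda^{-1})\,\partial_x(\eps\Omega\,w_1^\pm),
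$$
and insert the first formula of (\ref{drift}) in the first summand and the second formula in the second. Call a \emph{factor} any of $\tilde m^\pm$, $\phi^\pm$, $w^\pm$, or a first derivative of one of them. Each of $\tilde m^\pm,\phi^\pm,w^\pm$ is a polynomial in $X$ without constant term, formed with uniformly bounded multipliers and the coefficient $b_\nu$. By (\ref{tame}), every factor $A$ satisfies
$$
|A(X)|_{5/2}\le Ca,\qquad|A(X+e)-A(X)|_\gamma\le C|e|_{\gamma+1},\quad\gamma\in\{2,\tfrac52\}.
$$
Another application of (\ref{tame}) shows that a product of two or three factors changes by at most $Ca|e|_{7/2}$ in the norm $|\cdot|_{5/2}$. With one exception, every remaining term is such a product, combined with averages in $\theta$, bounded multipliers, or the operator $(G^*G)^{-1}G^*$. The exception is
$$
(G^*G)^{-1}G^*-(G_\nu^*G_\nu)^{-1}G_\nu^*
$$
applied to the linear part of $\mathcal H^\pm$. By the Lipschitz property of $(G^*G)^{-1}G^*$, all these terms obey the same bound. Pairing with $e$ gives $Ca|e|_{7/2}^2$. We finish by taking $a_0$ small and using Young's inequality.
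\end{proof}

\section{Proof of Theorem \ref{main}}

Let $T$ be as in (\ref{anomaly}). For a small constant $\delta>0$, which will not depend on $s$ or $\nu$, set
$$
a(t)=\delta e^{\sigma(t-T)},\qquad\omega(t)=\eps^{1/2}+a(t),\qquad X_0(t)=a(t)X_\sharp(t).
$$
Throughout this section, $\nu$ is small depending on $s$ and $\delta$.

Let $\phi^\pm_0$ be the potentials $\Lambda^{-1}v^\pm$ associated with $X_0(0)$, and let $Y_0$ be a primitive of $b_*|_{t=0}$. We take the initial data
$$
z^\pm|_{t=0}=(u_*\pm B_*)|_{t=0}+(\partial_y,-\partial_x)\big[\eps\phi_0^\pm\big(x,N(y-Y_0(x))\big)\big].
$$
They are real-analytic and divergence-free. Since $a(0)=\delta\nu^{2s}$, the perturbation has $C^s$ norm at most $C_sN^s\nu^{2s}$, which gives (\ref{close}). The global smooth solution of (\ref{MHD}) defines a smooth solution $X$ of (\ref{abstract}) with $X(0)=X_0(0)$. We shall prove that it stays close to $X_0$ until time $T$.

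\subsection{Approximate solutions}

Put $X_{-1}=0$, and define $X_{j+1}$ for $j\ge0$ by
$$
\partial_tX_{j+1}=\mathcal L_0X_{j+1}+\mathcal R(X_j),\qquad X_{j+1}(0)=X_0(0).
$$
The residual of $X_j$ is
$$
R_j=\mathcal F(X_j)-\partial_tX_j=\mathcal R(X_j)-\mathcal R(X_{j-1}),
$$
and $X_{j+1}-X_j$ solves (\ref{L0}) with source $R_j$ and zero data. Let $\rho_j=\frac12(1+2^{-j})\rho_0$. We claim that there are $C_j,\omega_j>0$, independent of $s$, $\delta$, and $\nu$, such that
\begin{equation}\label{picard}
\|X_j\|_{\rho_j}\le a,\qquad\|R_j\|_{\rho_{j+1}}+\|X_{j+1}-X_j\|_{\rho_{j+1}}\le C_j\,a\,\omega^{j+1}
\end{equation}
at all times $t\le T$ with $\omega(t)\le\omega_j$, provided that $\nu$ is also small depending on $j$.

We argue by induction. The bounds for smaller indices and (\ref{mode}) give the first inequality if $\omega_j$ is small. They also give $\|X_j-X_{j-1}\|_{\rho_j}\le Ca\omega^j$. By Lemma \ref{nonlinear}(i),
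$$
\|R_j\|_{\rho_{j+1}}\le C(\eps+a)a\omega^j\le C\big(\eps^{1+j/2}a+a^2\omega^j\big).
$$
The function $\omega$ increases, and $a^2$ grows at the rate $2\sigma$. Duhamel's formula and (\ref{growth}) therefore give
$$
\|X_{j+1}-X_j\|_{\rho_{j+1}}\le C\big((1+T)^{q+1}\eps^{1+j/2}a+a^2\omega^j\big).
$$
Since $(1+T)^{q+1}\eps^{1/2}\le1$ for small $\nu$, the claim follows.

\subsection{Control of the error}

We use the norms $|\cdot|_\gamma$ with the decreasing radius $\rho(t)=\frac14\rho_0-C_*a(t)$. Let $e=X-X_j$, and consider a time interval on which (\ref{picard}) holds and $|e|_3\le a$. Differentiation of the weight contributes the term
$$
-C_*\sigma a\,\big||\xi|_*^{1/2}e\big|_3^2
$$
to $\frac12\frac d{dt}|e|_3^2$, where $|\xi|_*^{1/2}$ acts as a Fourier multiplier. Since $|\xi|\le|\xi|_*+\eps^2k^2+n^2$, we have
$$
|e|_{7/2}^2\le|e|_3^2+\rho_0\big||\xi|_*^{1/2}e\big|_3^2+\rho_0|\nabla_\eps e|_3^2 .
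$$
Fix $C_*$ large, and then take $\delta$ small, so that in particular $\rho\ge0$ on $[0,T]$. The last term in Lemma \ref{nonlinear}(ii) is then absorbed by the decrease of the radius and by the diffusion. We obtain
\begin{equation}\label{gronwall}
\frac d{dt}|e|_3\le L|e|_3+C_j\,a\,\omega^{j+1},
\end{equation}
where $L$ is independent of $j$, $s$, $\delta$, and $\nu$.

Fix an integer $j_0\ge1$ with $(j_0+1)\sigma\ge L+1$, and define $T_1\in(0,T)$ by $a(T_1)=\eps^{1/2}$. We use different approximations before and after $T_1$, so that the final amplitude $\delta$ does not depend on $s$.

On $[0,T_1]$ we have $\omega\le2\eps^{1/2}$, and (\ref{picard}) is available for any fixed $j$. As long as $|e|_3\le a$, inequality (\ref{gronwall}) gives
$$
|X-X_j|_3\le C_j'\,Te^{LT}\eps^{(j+2)/2}.
$$
Both $e^{LT}$ and $1/a(0)$ are bounded by powers of $1/\eps$ that depend on $s$. Choose $j=j(s)\ge j_0$ so large that the right side is at most $a(0)\eps^{j_0}$ for small $\nu$. By continuity, the estimate then holds on all of $[0,T_1]$. Summing (\ref{picard}) from $j_0$ to $j-1$, we get for small $\nu$
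$$
|X-X_{j_0}|_3(T_1)\le a(0)\eps^{j_0}+C_s\eps^{(j_0+2)/2}\le a(T_1)^{j_0+1}.
$$

On $[T_1,T]$ we have $\omega\le2a$. Take $\delta<1$ so small that $2\delta\le\omega_{j_0}$ and $2^{j_0+1}C_{j_0}\delta\le1$. For $e=X-X_{j_0}$, inequality (\ref{gronwall}) becomes
$$
\frac d{dt}|e|_3\le L|e|_3+a^{j_0+1}.
$$
By the choice of $j_0$, the function $a^{j_0+1}$ is a supersolution. It is strictly smaller than $a$, so continuity gives $|e|_3\le a^{j_0+1}$ on $[T_1,T]$.

Combining the two intervals with (\ref{picard}), we conclude that
\begin{equation}\label{final}
|X-X_0|_3\le Ca\omega\quad\mbox{on }[0,T]
\end{equation}
for small $\nu$, with $C$ independent of $s$ and $\delta$.

\subsection{Dissipation rate}

By (\ref{final}), $X$ is uniformly bounded in the Sobolev space $H^3(\T^2)$ with respect to $(x,\theta)$. The same then holds for $m^\pm$ and $w^\pm$. Returning to $(x,y)$, we obtain $|u|+|B|\le C$ and $\nu E\le C\nu N^2\le C$ on $[0,T]$.

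After a last decrease of $\delta$, estimates (\ref{mode}) and (\ref{final}) give $\|(v^+,v^-)\|_{L^2}\ge\frac12c_\sharp a$. Since $\partial_yz^\pm=Nw_\theta^\pm$ and $\langle w^\pm\rangle=0$, estimate (\ref{coercive}) implies
$$
\nu E=\frac\nu4\sum_\pm\|\nabla z^\pm\|_{L^2}^2\ge\frac{\mu_\nu}4\sum_\pm\|w^\pm\|_{L^2}^2\ge c\,a(t)^2 .
$$
On $[T-1,T]$ we have $a(t)\ge\delta e^{-\sigma}$, a positive constant independent of $s$ and $\nu$. This proves (\ref{anomaly}) and Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{AD} D. Albritton and N. De Nitti, Sharp bounds on enstrophy growth for viscous scalar conservation laws, Nonlinearity 36 (2023).
\bibitem{AP} D. Ayala and B. Protas, On maximum enstrophy growth in a hydrodynamic system, Physica D 240 (2011).
\bibitem{BW} D. Biskamp and H. Welter, Dynamics of decaying two-dimensional magnetohydrodynamic turbulence, Phys. Fluids B 1 (1989).
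\bibitem{BD} E. Bru\`e and C. De Lellis, Anomalous dissipation for the forced 3D Navier--Stokes equations, Comm. Math. Phys. 400 (2023).
\bibitem{CKS} R. Caflisch, I. Klapper, and G. Steele, Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD, Comm. Math. Phys. 184 (1997).
\bibitem{CGP} J.-Y. Chemin, I. Gallagher, and M. Paicu, Global regularity for some classes of large solutions to the Navier--Stokes equations, Ann. of Math. 173 (2011).
\bibitem{CP} A. Cheskidov and Q. Peng, Anomalous dissipation at Onsager-critical regularity, arXiv:2512.24568.
\bibitem{DP} L. De Rosa and J. Park, No anomalous dissipation in two-dimensional incompressible fluids, arXiv:2403.04668.
\bibitem{DKZ} M. Dolce, N. Knobel, and C. Zillinger, Large norm inflation of the current in the viscous, non-resistive magnetohydrodynamics equations, arXiv:2410.22804.
\bibitem{FLS} D. Faraco, S. Lindberg, and L. Sz\'ekelyhidi Jr., Bounded solutions of ideal MHD with compact support in space-time, Arch. Ration. Mech. Anal. 239 (2021).
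\bibitem{GS} M. Giardi and L. Sz\'ekelyhidi Jr., Onsager's conjecture for ideal magnetohydrodynamics, arXiv:2609.19506.
\bibitem{Grenier} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).
\bibitem{HP} J. Heyvaerts and E. R. Priest, Coronal heating by phase-mixed shear Alfv\'en waves, Astron. Astrophys. 117 (1983).
\bibitem{HBAL} A. Hillier, A. Barker, I. Arregui, and H. Latter, On Kelvin--Helmholtz and parametric instabilities driven by coronal waves, Mon. Not. R. Astron. Soc. 482 (2019).
\bibitem{JY} I.-J. Jeong and T. Yoneda, Quasi-streamwise vortices and enhanced dissipation for the incompressible 3D Navier--Stokes equations, arXiv:2012.14621.
\bibitem{KYP} D. Kang, D. Yun, and B. Protas, Maximum amplification of enstrophy in three-dimensional Navier--Stokes flows, J. Fluid Mech. 893 (2020).
\bibitem{Kato} T. Kato, Perturbation Theory for Linear Operators, 2nd ed., Springer, 1976.
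\bibitem{KZ} N. Knobel and C. Zillinger, On echoes in magnetohydrodynamics with magnetic dissipation, arXiv:2301.06935.
\bibitem{LH} A. Lifschitz and E. Hameiri, Local stability conditions in fluid dynamics, Phys. Fluids A 3 (1991).
\bibitem{MNY} C. Miao, Y. Nie, and W. Ye, Sharp non-uniqueness of weak solutions to 2D magnetohydrodynamic equations, arXiv:2605.25097.
\bibitem{Orr} W. M'F. Orr, The stability or instability of the steady motions of a perfect liquid and of a viscous liquid, Proc. Roy. Irish Acad. A 27 (1907).
\bibitem{PZZ} M. Paicu, P. Zhang, and Z. Zhang, On the hydrostatic approximation of the Navier--Stokes equations in a thin strip, Adv. Math. 372 (2020).
\bibitem{Pouquet} A. Pouquet, On two-dimensional magnetohydrodynamic turbulence, J. Fluid Mech. 88 (1978).
\bibitem{ST} M. Sermange and R. Temam, Some mathematical questions related to the MHD equations, Comm. Pure Appl. Math. 36 (1983).
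\bibitem{SS} P. L. Similon and R. N. Sudan, Energy dissipation of Alfv\'en wave packets deformed by irregular magnetic fields in solar-coronal arches, Astrophys. J. 336 (1989).
\end{thebibliography}

\end{document}
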